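\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CU}{\mathcal U}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Thu}{\mathfrak m_{\mathrm{Thu}}}
\newcommand{\FN}{\mathfrak n}
\newcommand{\sg}{\mathsf g}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\renewcommand{\epsilon}{\varepsilon}
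\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Rate of equidistribution of multicurves]{On the rate of equidistribution of multicurves of given type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group orbit of any tuple of multicurves equidistributes at a polynomial rate. This gives a power-saving error term for the count of curves of every topological type, on surfaces with or without boundary. We also bound the best possible exponent from above.
\end{abstract}

\maketitle

\section{Introduction}
We work on a compact, connected, orientable surface $\Sigma$ of genus $g$ with $r$ boundary components, assuming only that
$$d=6g-6+2r>0.$$
We write $\Gamma=\Map(\Sigma)$ for the mapping class group, $\CC(\Sigma)$ for the space of currents, $\ML$ for the space of measured laminations and $\Thu$ for the Thurston measure. Curves are primitive and non-peripheral, but they may cross themselves. A multicurve is a non-zero finite sum of curves with positive real weights, and a $k$-multicurve is an ordered $k$-tuple of multicurves.

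\subsection*{Counting with an error term}
Mirzakhani \cite{M08,M16} proved that the number of curves of given type and hyperbolic length at most $L$ is asymptotic to a multiple of $L^d$. Erlandsson and Souto extended this to general notions of length \cite{ESbook} and to arbitrary $k$-multicurves \cite{ES}. These results come without a rate.

On closed surfaces, a power-saving error term was obtained by Eskin, Mirzakhani and Mohammadi \cite{EMM} for simple rational multicurves, and by Arana-Herrera \cite{AH3} for filling multicurves, in the latter case keeping track of the individual components. Finer results exist for the one-holed torus \cite{MR,BFL}. The problem for non-simple curves appears as \cite[Problem 18.2]{Wright}. The non-filling case was left open in \cite{AH3}, and we know of no later solution. Here we treat all types on all surfaces.

To speak of a rate one needs some regularity. In Section \ref{sec currents} we define a metric $\dist$ inducing the usual topology of $\CC(\Sigma)$. A {\em length function} on $\CC(\Sigma)^k$ is a homogeneous Lipschitz function $F\ge0$ which is positive on non-zero tuples of currents supported in the interior of $\Sigma$. For $k=1$ the examples include the intersection number with any filling current, and the stable length of any Riemannian metric or any word metric. For general $k$ one can take sums and maxima of such functions of the components.

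\begin{sat}\label{thm counting}
There is $\kappa=\kappa(\Sigma)>0$ such that for every $k$-multicurve $\vec\gamma^o$ and every length function $F$ on $\CC(\Sigma)^k$ there is $C>0$ with
$$\vert\{\vec\gamma\in\Gamma\cdot\vec\gamma^o\text{ with }F(\vec\gamma)\le L\}\vert=C\cdot L^d+O(L^{d-\kappa})\qquad(L\ge1).$$
\end{sat}

Building on the simple case \cite{M16,AH0,Liu}, Erlandsson and Souto \cite{ES} found two limiting laws. The normalized vector of lengths of the components has a law $\mathfrak p_{\vec\gamma^o}$ on the simplex $\Delta_k=\{a\in\BR_{\ge0}^k,\ \sum a_i=1\}$. The ratio of two lengths $G$ and $F$ has a law $\mathfrak r_{G/F}$ on $\BR_{\ge0}$. Both limits are reached at a polynomial rate.

\begin{sat}\label{thm lengths}
There is $\kappa=\kappa(\Sigma)>0$ with the following property. Let $\vec\gamma^o$ be a $k$-multicurve, let $F,G$ be length functions on $\CC(\Sigma)$, and let $u$ be a bounded Lipschitz function on $\Delta_k\times\BR^k$. Then the average of
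$$u\left(\Big(\frac{F(\gamma_i)}{\sum_jF(\gamma_j)}\Big)_i,\Big(\frac{G(\gamma_i)}{F(\gamma_i)}\Big)_i\right)$$
over all $(\gamma_i)_i\in\Gamma\cdot\vec\gamma^o$ with $\sum_iF(\gamma_i)\le L$ equals
$$\iint u(a,(t,\dots,t))\ d\mathfrak p_{\vec\gamma^o}(a)\ d\mathfrak r_{G/F}(t)+O(L^{-\kappa}).$$
\end{sat}

\subsection*{Equidistribution in the space of currents}
Both statements come from the study of the measures
$$m(\vec\gamma^o,L)=\frac1{L^d}\sum_{\vec\gamma\in\Gamma\cdot\vec\gamma^o}\delta_{\frac1L\vec\gamma}$$
on $\CC(\Sigma)^k$. The main theorem of \cite{ES} says that they converge weak-* to
\begin{equation}\label{eq limit}
\FN_{\vec\gamma^o}=\mathbb D_*(\mathfrak q_{\vec\gamma^o}\otimes\Thu),\qquad\mathbb D((a_i)_i,\lambda)=(a_i\lambda)_i,
\end{equation}
where $\mathfrak q_{\vec\gamma^o}$ is an explicit non-zero finite measure on $\Delta_k$. The law $\mathfrak p_{\vec\gamma^o}$ is the normalization of $\mathfrak q_{\vec\gamma^o}$, and $\mathfrak r_{G/F}$ is the image under $G/F$ of the normalized Thurston measure of $\{F\le1\}$. Our main result makes this convergence effective. We write $\Vert f\Vert_{\Lip}$ for the sum of $\sup\vert f\vert$ and the Lipschitz constant of $f$.

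\begin{sat}\label{main}
There is $\kappa=\kappa(\Sigma)>0$ such that for every $k$-multicurve $\vec\gamma^o$, every compactly supported Lipschitz function $f$ on $\CC(\Sigma)^k$ and every $L\ge1$ we have
$$\left\vert\int f\,dm(\vec\gamma^o,L)-\int f\,d\FN_{\vec\gamma^o}\right\vert\le C\cdot\Vert f\Vert_{\Lip}\cdot L^{-\kappa},$$
where $C$ depends only on $\vec\gamma^o$ and on a compact set containing the support of $f$.
\end{sat}

By analogy with lattice points in $\BR^d$ one could hope that every $\kappa<1$ works. This is false as soon as $d>2$. Let $\vartheta$ be the second Lyapunov exponent of the Kontsevich--Zorich cocycle over the principal stratum of quadratic differentials, taken on the anti-invariant cohomology of the orientation cover, the first exponent being $1$. For $d>2$ we have $\vartheta>0$ by \cite{Trevino} (see also \cite{EKZ} for genus $0$).

\begin{sat}\label{thm sharp}
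Suppose that $d>2$. There is a $k$-multicurve $\vec\gamma^o$ such that, for every $\kappa>1-\vartheta$, the estimate of Theorem \ref{thm counting} fails for some $F$ and that of Theorem \ref{main} fails for some $f$.
\end{sat}

We do not determine the optimal exponent. Ours is not explicit, because it depends on the rate of mixing of the Teichm\"uller flow.

Let us describe the proof of Theorem \ref{main}. We regard mapping classes as operators on $\ML$. All but a power-saving proportion of those of norm at most $L$ turn out to be close to operators of rank one. Together with exponential mixing \cite{AGY,AR}, this shows that the rescaled group equidistributes at a polynomial rate. To pass from the group to an orbit, we spread each coset of $\Stab(\vec\gamma^o)$ over its elements of moderate norm with a partition of unity. A quantitative form of unique ergodicity shows that this partition is regular enough, and this is how infinite stabilizers are handled. The argument yields a Cauchy estimate, and \cite{ES} serves to identify the limit.

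Several ingredients have close relatives in the literature. Counting by thickening and mixing is Margulis's method \cite{Margulis}, brought to Teichm\"uller space in \cite{ABEM}. The rank one approximation is a version of Arana-Herrera's tracking principle \cite{AH2}, which he proved for closed surfaces by other means. Section \ref{sec ue} is in the spirit of \cite{Veech,Athreya,AF}. Comparing a curve with a simple resolution of it goes back to \cite{ES16}, and the extension of stable lengths to currents to \cite{EPS}.

Section \ref{sec background} collects background and Section \ref{sec operators} introduces operators. Sections \ref{sec ue} and \ref{sec first} contain the dynamics, and Section \ref{sec curves} deals with non-simple curves. We prove Theorem \ref{main} in Section \ref{sec main}, Theorems \ref{thm counting} and \ref{thm lengths} in Section \ref{sec counting}, and Theorem \ref{thm sharp} in Section \ref{sec example}.

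\section{Background}\label{sec background}
Fix a hyperbolic metric on $\Sigma$ with geodesic boundary. Let $\ell$ be the associated length on currents and $\iota$ the intersection form.

The letter $c$ denotes an exponent in $(0,1)$ which depends only on $\Sigma$ and may decrease from one occurrence to the next. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the choices made in this section and on any multicurve or compact set that has been fixed. They never depend on $L$, $\epsilon$ or a varying mapping class. For instance $\iota(\nu,\nu')\lesssim\ell(\nu)\ell(\nu')$. We fix a Lipschitz function $\chi:\BR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{Measured laminations}
Fix a pseudo-Anosov $\psi\in\Gamma$ in the principal stratum \cite{MS}; on the one-holed torus take any pseudo-Anosov. Let $\lambda_\pm\in\ML$ satisfy $\psi\lambda_\pm=\Theta^{\pm1}\lambda_\pm$ with $\Theta>1$ and $\iota(\lambda_+,\lambda_-)=1$. Put $\Lambda=\{\lambda_+,\lambda_-\}$, and for $x,y\in\ML$ set
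$$\vert x\vert=\iota(\lambda_+,x)+\iota(\lambda_-,x),\qquad\rho(x,y)=\sup_{w\in\ML,\ \vert w\vert=1}\vert\iota(x,w)-\iota(y,w)\vert.$$
Then $\vert x\vert\asymp\ell(x)$, and $\vert\cdot\vert$ is $2$-Lipschitz for the metric $\rho$. We use the following standard facts; see \cite{FLP,PH}.
\medskip

\noindent{\bf (1)} We have $\iota(\lambda_\pm,z)=0$ only if $z$ is a multiple of $\lambda_\pm$. After replacing $\psi$ by a power, there is a birecurrent train track whose cone $U\subset\ML$ is a neighborhood of $\lambda_+$ with $\psi(U)\subset U$, and $\psi$ acts on its weights by a primitive non-negative matrix $M$ \cite{PP}.
\medskip

\noindent{\bf (2)} Dehn--Thurston coordinates identify $\ML$ with $(\BR^2/\pm1)^{d/2}$ and $\Thu$ with a multiple of Lebesgue measure. Taking a simple curve $\alpha$ as a pants curve, we get $\Thu(\{\vert x\vert\le1,\ \iota(\alpha,x)\le\epsilon\})\lesssim\epsilon$.
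\medskip

\noindent{\bf (3)} The metric $\rho$ is comparable to the Euclidean distance in these coordinates. On the cone of a birecurrent train track it is comparable to the distance between weights. There are simple curves $\alpha_1,\dots,\alpha_N$ with $\rho(x,y)\asymp\max_i\vert\iota(x,\alpha_i)-\iota(y,\alpha_i)\vert$.

Here the upper bound for $\rho$ is the Lipschitz property of $\iota$ \cite{LS}. For the rest, finitely many intersection numbers embed $\ML$ piecewise linearly, and two non-negative homogeneous piecewise linear functions with finitely many pieces and the same zero set are comparable.
\medskip

\noindent{\bf (4)} For every multicurve $\gamma$ there is a simple curve $\alpha$ with $\iota(\alpha,\cdot)\lesssim\iota(\gamma,\cdot)$ on $\ML$. If $\gamma$ is filling any $\alpha$ works. Otherwise take a non-peripheral boundary component of the subsurface filled by $\gamma$.

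\subsection{Currents}\label{sec currents}
We view a current $\nu$ as a measure on $T^1\Sigma$, of mass $\ell(\nu)$, invariant under the flip and the geodesic flow. The orbit of a multicurve consists of currents supported in a fixed compact subset of the interior of $\Sigma$. See \cite{ESbook} for these facts.

Write $\vert pq\vert$ for the distance in the universal cover $\tilde\Sigma$. Let $\mathcal D$ be the set of symmetric, $\pi_1(\Sigma)$-invariant Borel functions $D:\tilde\Sigma\times\tilde\Sigma\to\BR$ such that
\begin{align*}
\vert D(p,q)-D(p',q')\vert&\le1&&\text{if }\vert pp'\vert,\vert qq'\vert\le1,\\
\vert D(p_1,p_3)-D(p_1,p_2)-D(p_2,p_3)\vert&\le1&&\text{if }p_2\in[p_1,p_3].
\end{align*}
Then $\vert D(p,q)\vert\lesssim1+\vert pq\vert$. Moreover $D$ is additive up to $O(1)$ whenever $p_2$ is within $O(1)$ of $[p_1,p_3]$. Denoting by $v(\cdot)$ a lift of the geodesic with initial vector $v$, set
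$$\ell_D(\nu)=\lim_{t\to\infty}\frac1t\int D(v(0),v(t))\,d\nu(v),\qquad\dist(\nu,\nu')=\sup_{D\in\mathcal D}\vert\ell_D(\nu)-\ell_D(\nu')\vert.$$
By almost additivity the limit exists, and it is reached at rate $\ell(\nu)/t$. On a curve represented by a deck transformation $\zeta$ its value is $\lim_nD(p,\zeta^np)/n$. On $\CC(\Sigma)^k$ we add the distances of the components.

Up to a constant factor, each of the following belongs to $\mathcal D$.
\begin{itemize}
\item The integral along $[p,q]$ of a flip-invariant Lipschitz function on $T^1\Sigma$.
\item The distance between the images of $p$ and $q$ under an equivariant quasi-isometry to a geodesic space, by the Morse lemma. Hence the stable length of any proper cocompact action on a geodesic space is a length function.
\item The mass, for a current $\sigma$, of the geodesics crossing $[p,q]$. The factor is $O(\ell(\sigma))$, so that
\begin{equation}\label{eq iota lip}
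\vert\iota(\sigma,\nu)-\iota(\sigma,\nu')\vert\lesssim\ell(\sigma)\dist(\nu,\nu').
\end{equation}
\end{itemize}
The first example shows that $\dist$ is a metric and that convergence in $\dist$ implies weak-* convergence. The converse holds too. Indeed, averaging over unit balls replaces each $D$ by a uniformly Lipschitz function at bounded distance from it, and for fixed $t$ the resulting integrands form an equicontinuous family.

\subsection{Quadratic differentials}
Let $\CQ\subset\ML\times\ML$ be the open set of pairs $(x,y)$ such that $\iota(x,z)+\iota(y,z)>0$ for all non-zero $z\in\ML$. Taking vertical and horizontal foliations identifies the space of non-zero marked integrable quadratic differentials with $\CQ$ \cite{GM}; boundary components become punctures. The area becomes $\iota(x,y)$, and the Masur--Veech measure becomes a multiple of $dq=\Thu\otimes\Thu$ \cite{Mearth}. The group $\Gamma$ acts properly discontinuously and commutes with $\SL_2\BR$. The Teichm\"uller flow is $g_t(x,y)=(e^tx,e^{-t}y)$.

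Suppose that $\sg\in\SL_2\BR$ has first row $(a,b)$ and $\sg(x,y)=(x',y')$. Measuring simple curves along flat geodesic representatives gives $\iota(x',\cdot)\le\vert a\vert\iota(x,\cdot)+\vert b\vert\iota(y,\cdot)$, and similarly for $y'$. Using this for $\sg$ and $\sg^{-1}$ we get $\rho(\sg q,q)\lesssim\Vert\sg-I\Vert$ for $q$ and $\sg$ in compact sets.

By proper discontinuity, a $\Gamma$-orbit meets a given compact subset of $\CQ$ a bounded number of times. So if $f$ is Lipschitz and supported in a fixed compact set, then $\hat f=\sum_{\phi\in\Gamma}f\circ\phi$ satisfies
\begin{equation}\label{eq folded}
\vert\hat f(q)\vert\lesssim\Vert f\Vert_{\Lip},\qquad\vert\hat f(\sg q)-\hat f(q)\vert\lesssim\Vert f\Vert_{\Lip}\Vert\sg-I\Vert
\end{equation}
for all $q\in\CQ$ and all $\sg$ in a compact set.

Let $\CM$ be the quotient of the area one locus by $\Gamma$, with its Masur--Veech probability measure. Let $r_\theta\in\SO_2$ be the rotation by $\theta$, and set $\Vert f\Vert_*=\Vert f\Vert_2+\sup_\theta\Vert f\circ r_\theta-f\Vert_2/\vert\theta\vert$. We will use the spectral gap for the action of $\SL_2\BR$ on $L^2(\CM)$, proved in \cite[Theorem 1.1]{AR} following \cite{AGY}, in the form given by Ratner's estimates \cite{Ratner}.

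\begin{named}{Exponential mixing}
There is $\beta>0$ such that for all $f,f'\in L^2(\CM)$ and $t\ge0$
\begin{equation}\label{eq mixing}
\left\vert\int f\cdot(f'\circ g_t)-\int f\int f'\right\vert\lesssim e^{-\beta t}\Vert f\Vert_*\Vert f'\Vert_*.
\end{equation}
\end{named}

\section{Mapping classes as operators}\label{sec operators}
An {\em operator} is a map $A:\ML\to\ML$ which has an adjoint $A^*:\ML\to\ML$, meaning that $\iota(Az,w)=\iota(z,A^*w)$ for all $z,w$. For $\phi\in\Gamma$ and $L>0$, the map $\phi/L$ is an operator with adjoint $\phi^{-1}/L$. For $a,b\in\ML$ the map $a\otimes b:z\mapsto\iota(b,z)a$ is an operator with adjoint $b\otimes a$, and we say that it has {\em rank one}. We endow the set $\CO$ of operators with the distance
$$\Vert A-A'\Vert=\sup_{\vert z\vert=\vert w\vert=1}\vert\iota(Az,w)-\iota(A'z,w)\vert,$$
and write $\Vert A\Vert$ for the distance to $0$. Directly from the definitions, $\Vert A^*\Vert=\Vert A\Vert$ and
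$$\vert Az\vert\le2\Vert A\Vert\vert z\vert,\quad\rho(Az,Az')\le2\Vert A\Vert\rho(z,z'),\quad\Vert AB-A'B\Vert\le2\Vert A-A'\Vert\Vert B\Vert.$$
Applying fact (3) once in each variable gives
\begin{equation}\label{eq matrix}
\Vert A-A'\Vert\asymp\max_{i,j}\vert\iota(A\alpha_i,\alpha_j)-\iota(A'\alpha_i,\alpha_j)\vert.
\end{equation}

\begin{lem}\label{lem boxes}
There are $c_0>0$, compact neighborhoods $B_\lambda\subset\ML$ of the two points $\lambda\in\Lambda$, and a compact set $\Omega\subset\CQ$ such that:
\begin{enumerate}
\item[(a)] If $\Vert A\Vert\ge1/4$, then $\iota(A\lambda,\mu)\ge2c_0$ for some $\lambda,\mu\in\Lambda$.
\item[(b)] If $\Vert A\Vert\le1$ and $\iota(A\lambda,\mu)\ge c_0$ with $\lambda,\mu\in\Lambda$, then $(Au,v)$ and $(u,A^*v)$ lie in $\Omega$ for all $u\in B_\lambda$ and $v\in B_\mu$.
\item[(c)] Let $\Omega'\subset\CQ$ be compact, $L\ge1$ and $A=\phi/L$ with $\phi\in\Gamma$. If $(Au,v)$ and $(u,A^*v)$ lie in $\Omega'$ for some $u,v$, then $\Vert\phi\Vert\lesssim L$.
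\end{enumerate}
\end{lem}
\begin{proof}
For (a), note that
$$\vert Az\vert=\sum_{\mu\in\Lambda}\iota(z,A^*\mu)\lesssim\vert z\vert\sum_{\mu\in\Lambda}\vert A^*\mu\vert=\vert z\vert\sum_{\lambda,\mu\in\Lambda}\iota(A\lambda,\mu).$$

By fact (1), the pairs $(x,\mu)$ with $\mu\in\Lambda$, $\vert x\vert\le2$ and $\iota(x,\mu)\ge c_0$ form a compact subset of $\CQ$. Let $\Omega$ be a compact neighborhood of this set and of its mirror image. Since $A$ and $A^*$ are $2$-Lipschitz, (b) holds for small enough $B_\lambda$.

In the situation of (c) we have
$$\vert\phi z\vert\lesssim\iota(\phi z,Au)+\iota(\phi z,v)=\tfrac1L\iota(z,u)+L\,\iota(z,A^*v)\lesssim L\vert z\vert.\qedhere$$
\end{proof}

The next lemma turns estimates of measure into estimates of cardinality.

\begin{lem}\label{lem shadows}
One can assign to each $\phi\in\Gamma$ a set $S_\phi=\phi(B_\lambda)$, with $\lambda\in\Lambda$, so that $\vert x\vert\asymp\Vert\phi\Vert$ for $x\in S_\phi$ and
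$$\vert\{\phi\in\Gamma\text{ with }S_\phi\subset E\}\vert\lesssim\Thu(E)$$
for all Borel sets $E\subset\ML$. In particular $\vert\{\phi\in\Gamma,\ \Vert\phi\Vert\le L\}\vert\lesssim L^d$ for all $L>0$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem boxes}(a) to $A=\phi/\Vert\phi\Vert$ to get $\lambda$ and $\mu$, and set $S_\phi=\phi(B_\lambda)$. For $x=\phi u\in S_\phi$, part (b) gives $\vert x\vert\asymp\Vert\phi\Vert$. It also shows that
$$\phi^{-1}\Big(x,\frac\mu{\vert x\vert}\Big)=\Big(u,\frac{\Vert\phi\Vert}{\vert x\vert}A^*\mu\Big)$$
lies in a fixed compact subset of $\CQ$. Given $x$ and $\mu$, this happens for boundedly many $\phi$. So the sets $S_\phi$ have bounded overlap, and $\Thu(S_\phi)=\Thu(B_\lambda)\gtrsim1$.
\end{proof}

\section{Unique ergodicity with a rate}\label{sec ue}
For almost every $x$, the only laminations disjoint from $x$ are its multiples. The goal of this section is a polynomial version of this statement.

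\begin{prop}\label{prop ue}
For every $\epsilon\in(0,1]$ there is a Borel cone $E_\epsilon\subset\ML$ with $\Thu(E_\epsilon\cap\{\vert x\vert\le1\})\lesssim\epsilon^c$ such that
\begin{equation}\label{eq ue}
\rho(z,\vert z\vert x)\lesssim\epsilon^c\vert z\vert+\epsilon^{-1}\iota(x,z)
\end{equation}
for all $z\in\ML$ and all $x\notin E_\epsilon$ with $\vert x\vert=1$.
\end{prop}

For $q=(x,y)\in\CQ$ put $\vert w\vert_q=\iota(x,w)+\iota(y,w)$ and
$$\omega_q(z)=\inf_{s\ge0}\ \sup_{w\neq0}\frac{\vert\iota(z,w)-s\,\iota(x,w)\vert}{\vert w\vert_q}.$$
We have $\omega_{\phi q}(\phi z)=\omega_q(z)$. Since $\vert w\vert_{g_tq}\le e^t\vert w\vert_q$ for $t\ge0$, the function $t\mapsto e^t\omega_{g_tq}(z)$ is non-decreasing. For $q$ in a compact set,
\begin{equation}\label{eq omega}
\omega_q(z)\asymp\inf_{s\ge0}\rho(z,sx)\lesssim\vert z\vert\asymp\vert z\vert_q.
\end{equation}
We first show that each passage near the periodic orbit of $\psi$ gains a factor $2$.

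\begin{lem}\label{lem contraction}
There are $\tau,C>0$ and a relatively compact neighborhood $\CU$ of $q_0=(\lambda_+,\lambda_-)$ in $\CQ$ such that for all $q=(x,y)\in\CU$ and $z\in\ML$
$$\omega_q(z)\le\tfrac12e^\tau\omega_{g_\tau q}(z)+C\,\iota(x,z).$$
\end{lem}
\begin{proof}
Let $U$ and $M$ be as in fact (1), and identify the points of $U$ with their weights. By the Perron--Frobenius theorem there is a positive linear form $p$ with $p\circ M=\Theta p$ and $\Vert M^n\vert_{\ker p}\Vert=o(\Theta^n)$.

Choose a compact neighborhood $\mathcal N$ of $q_0$ such that, for $(x,y)\in\mathcal N$, we have $x\in U$ and $\iota(x,z)\gtrsim\vert z\vert$ for all $z\notin U$. By fact (3) and \eqref{eq omega},
\begin{equation}\label{eq linear}
\omega_q(z)\asymp\Big\Vert z-\frac{p(z)}{p(x)}x\Big\Vert\qquad\text{for }q=(x,y)\in\mathcal N\text{ and }z\in U.
\end{equation}
Let $n$ be large and $\tau=n\log\Theta$. The map $\psi^{-n}g_\tau$ fixes $q_0$, so the set $\CU$ of those $q\in\mathcal N$ with $q'=(x',y')=\psi^{-n}g_\tau q\in\mathcal N$ is a neighborhood of $q_0$. Put $z'=\psi^{-n}z$, so that $\omega_{g_\tau q}(z)=\omega_{q'}(z')$.

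If $z'\in U$, then $z\in U$ and
$$z-\frac{p(z)}{p(x)}x=M^n\Big(z'-\frac{p(z')}{p(x')}x'\Big).$$
The vector in parentheses lies in $\ker p$. For large $n$, \eqref{eq linear} thus gives $\omega_q(z)\le\frac12\Theta^n\omega_{q'}(z')$. Fix such an $n$. If instead $z'\notin U$, then
$$\omega_q(z)\lesssim\vert z\vert\lesssim\vert z'\vert\lesssim\iota(x',z')=\Theta^n\iota(x,z).\qedhere$$
\end{proof}

Next we show that such passages are frequent.

\begin{lem}\label{lem deviations}
Let $V:\CM\to[0,1]$ have positive integral and satisfy $\vert V(\sg q)-V(q)\vert\lesssim\Vert\sg-I\Vert$ for all $q$ and for $\sg$ in compact sets. There is $c_1>0$ such that, for all $T\ge0$, the set of $q$ with $\int_0^TV(g_tq)\,dt\le c_1T$ has measure $O(e^{-c_1T})$.
\end{lem}
\begin{proof}
Set $f_T(q)=\exp(-\int_0^TV(g_tq)\,dt)$, and let $\bar f_T(q)$ be the mean of $f_T(r_\theta q)$ over $\theta$. By Markov's inequality it suffices to prove that $\Vert\bar f_T\Vert_2$ decays exponentially. The constants below are independent of $T$ and of $T_0\ge0$.

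Let $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, so that $g_tu_s=u_{e^{2t}s}g_t$. The regularity of $V$ gives $f_{T_0}(u_{e^{-2T_0}s}q)\asymp f_{T_0}(q)$ for $s\in[0,1]$. It also gives $f_T(\mathsf bq)\asymp f_T(q)$ for $\mathsf b$ in a compact set of lower triangular matrices with positive diagonal, because the flow contracts the lower unipotent subgroup exponentially.

For $s\in[0,1]$, the matrix $u_s$ is the product of such a $\mathsf b$ and a rotation by the angle $\arctan s$. This has two consequences: the mean of $f_T(u_sr_\theta q)$ over $\theta$ is comparable to $\bar f_T(q)$, and $\int_0^1f_T(u_sq)\,ds\lesssim\bar f_T(q)$. With $d\theta$ normalized to have mass one, we obtain
\begin{align*}
\bar f_{T_0+T}(q)&\lesssim\int\!\!\int_0^1f_{T_0+T}(u_{e^{-2T_0}s}r_\theta q)\,ds\,d\theta\\
&\lesssim\int f_{T_0}(r_\theta q)\int_0^1f_T(u_sg_{T_0}r_\theta q)\,ds\,d\theta
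\lesssim\int f_{T_0}(r_\theta q)\,\bar f_T(g_{T_0}r_\theta q)\,d\theta.
\end{align*}
Let $a=\Vert\bar f_T\Vert_2$ and $b\ge1$. The rotation invariant function $\xi=\max(\bar f_T-ab,0)$ satisfies $\Vert\xi\Vert_2\le a$ and $\int\xi\le a/b$. Put $P\xi(q)=\int\xi(g_{T_0}r_\theta q)\,d\theta$. Testing \eqref{eq mixing} against rotation invariant functions gives $\Vert P\xi\Vert_2\lesssim a/b+e^{-\beta T_0}a$. Since $\bar f_T\le ab+\xi$ and $f_{T_0}\le1$, we get
$$\Vert\bar f_{T_0+T}\Vert_2\lesssim\big(b\Vert f_{T_0}\Vert_2+1/b+e^{-\beta T_0}\big)\Vert\bar f_T\Vert_2.$$
By ergodicity $\Vert f_{T_0}\Vert_2\to0$ as $T_0\to\infty$. Choosing first $b$ and then $T_0$ large, we have $\Vert\bar f_{T_0+T}\Vert_2\le\frac12\Vert\bar f_T\Vert_2$ for all $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop ue}]
Take a Lipschitz function $f\ge0$ supported in $\CU$ with $f(q_0)>0$. By \eqref{eq folded}, Lemma \ref{lem deviations} applies to $V=\min(1,\hat f)$. Define $T$ by $e^{2T}=1/\epsilon$.

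Let $q=(x,y)$ have area one, lie in a fixed compact set, and satisfy $\int_0^TV(g_tq)\,dt>c_1T$. Then there are $\tau$-separated times $0\le t_0<\dots<t_n\le T$ with $g_{t_i}q\in\Gamma\CU$ and $n+1\ge c_1T/(2\tau)$. By Lemma \ref{lem contraction}, the non-decreasing function $\varphi(t)=e^t\omega_{g_tq}(z)$ satisfies
$$\varphi(t_i)\le\tfrac12\varphi(t_{i+1})+Ce^{2T}\iota(x,z).$$
From \eqref{eq omega} and $\Gamma$-invariance we also have
$$\varphi(t_n)\lesssim e^{t_n}\vert z\vert_{g_{t_n}q}=e^{2t_n}\iota(x,z)+\iota(y,z).$$
Hence $\omega_q(z)=\varphi(0)\lesssim2^{-n}\vert z\vert+e^{2T}\iota(x,z)$. By \eqref{eq omega}, and since $\vert\cdot\vert$ is Lipschitz, $x/\vert x\vert$ satisfies \eqref{eq ue} for all $z$.

Now cover $\{1/2\le\vert x\vert\le1\}$ by finitely many open sets $O$, each with a non-empty open set $O'$ such that $O\times O'$ is relatively compact in $\CQ$. Fix the constants in \eqref{eq ue} to be those obtained above for the area one rescalings of these products. Let $E_\epsilon$ be the open cone over the set of unit $x$ for which \eqref{eq ue} fails for some $z$.

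If $x\in E_\epsilon\cap O$, then every point of $\{x\}\times O'$ rescales into the exceptional set of Lemma \ref{lem deviations}. Fubini's theorem gives $\Thu(E_\epsilon\cap O)\lesssim e^{-c_1T}$, and the claim follows by homogeneity.
\end{proof}

\section{Equidistribution of the group}\label{sec first}
We start with two consequences of Proposition \ref{prop ue}. The first is that most mapping classes almost have rank one.

\begin{prop}\label{prop rank one}
Let $L\ge1$. For all but $O(L^{d-c})$ of the $\phi\in\Gamma$ with $\Vert\phi\Vert\le L$ there is a rank one operator $R$ with $\Vert\phi/L-R\Vert\lesssim L^{-c}$.
\end{prop}
\begin{proof}
Let $\epsilon=L^{-1/2}$. By Lemma \ref{lem shadows}, at most $O(\epsilon^cL^d)$ of these $\phi$ have $S_\phi\subset E_\epsilon$. For any other $\phi$, choose $\phi u\in S_\phi\setminus E_\epsilon$ and put $x=\phi u/\vert\phi u\vert$. We have $\vert\phi u\vert\asymp\Vert\phi\Vert\gtrsim1$, so $\iota(x,\phi z)=\iota(u,z)/\vert\phi u\vert\lesssim1$ when $\vert z\vert=1$. By \eqref{eq ue},
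$$\rho(\phi z,\vert\phi z\vert x)\lesssim L^{1-c}.$$
Choose $\mu\in\Lambda$ with $\iota(x,\mu)\ge1/2$. Intersecting with $\mu$ gives $\vert\phi z\vert\,\iota(x,\mu)=\iota(z,\phi^{-1}\mu)+O(L^{1-c})$. So we can take $R=(x\otimes\phi^{-1}\mu)/(L\,\iota(x,\mu))$.
\end{proof}

The second will control stabilizers. For a multicurve $\gamma$ consider the Lipschitz function on $\CO$ given by
$$\sigma_\gamma(A)=\min_{\vert z\vert=1}\big(\vert Az\vert+\iota(\gamma,z)\big).$$

\begin{lem}\label{lem thin}
For $L>0$ and $\epsilon\in(0,1]$, the number of $\phi\in\Gamma$ with $\Vert\phi\Vert\le L$ and $\sigma_\gamma(\phi/L)\le\epsilon$ is $O(\epsilon^cL^d)$.
\end{lem}
\begin{proof}
Let $\alpha$ be given by fact (4). For such a $\phi$ there is $z$ with $\vert z\vert=1$, $\vert\phi z\vert\le\epsilon L$ and $\iota(\alpha,z)\lesssim\epsilon$. Any point $x=\phi^{-1}u/L$ of $\frac1LS_{\phi^{-1}}$ satisfies $\vert x\vert\lesssim1$ and $\iota(x,z)=\iota(u,\phi z)/L\lesssim\epsilon$.

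Put $\eta=\epsilon^{1/3}$. If $\vert x\vert\ge\eta$ and $x\notin E_\eta$, then \eqref{eq ue} gives $\rho(z,x/\vert x\vert)\lesssim\eta^c+\eta$, and hence $\iota(\alpha,x)\lesssim\eta^c$. Thus $\frac1LS_{\phi^{-1}}$ lies in a bounded part of
$$\{\vert x\vert<\eta\}\cup E_\eta\cup\{\iota(\alpha,x)\lesssim\eta^c\}.$$
This bounded set does not depend on $\phi$, and it has measure $O(\epsilon^c)$ by fact (2). Lemma \ref{lem shadows} finishes the proof.
\end{proof}

We need exponential mixing in the following form.

\begin{lem}\label{lem mixing}
Let $\Phi$ be a Lipschitz function on $\CQ\times\CQ$ supported in a fixed compact set, and put $I_T(\Phi)=\sum_{\phi\in\Gamma}\int_\CQ\Phi(q,\phi^{-1}g_Tq)\,dq$. For $T'\ge T\ge0$ we have $\vert I_T(\Phi)-I_{T'}(\Phi)\vert\lesssim\Vert\Phi\Vert_{\Lip}e^{-cT}$.
\end{lem}
\begin{proof}
Suppose first that $\Phi(q,q')=f(q)f'(q')$. Up to a constant factor, $I_T(\Phi)$ is the integral of $\hat f\cdot(\hat f'\circ g_T)$ over $\CQ/\Gamma$. Decompose this integral according to the area, which ranges over a compact interval. Each level set is a rescaled copy of $\CM$, so \eqref{eq folded} and \eqref{eq mixing} give
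$$\vert I_T(\Phi)-I_{T'}(\Phi)\vert\lesssim e^{-\beta T}\Vert f\Vert_{\Lip}\Vert f'\Vert_{\Lip}.$$

In general, assume $\Vert\Phi\Vert_{\Lip}=1$ and take a compact $\Omega'\subset\CQ$ such that $\Omega'\times\Omega'$ is a neighborhood of the support. By facts (2) and (3) there are partitions of unity at scale $\epsilon$ with $O(\epsilon^{-2d})$ members of Lipschitz norm $O(1/\epsilon)$. They approximate $\Phi$ by a sum of $O(\epsilon^{-4d})$ products, with an error $O(\epsilon)$ supported in $\Omega'\times\Omega'$. By proper discontinuity, $I_T$ is bounded on the indicator function of $\Omega'\times\Omega'$, uniformly in $T$. So $\vert I_T(\Phi)-I_{T'}(\Phi)\vert\lesssim\epsilon+\epsilon^{-4d-2}e^{-\beta T}$, and we take $\epsilon\asymp e^{-\beta T/(4d+3)}$.
\end{proof}

\begin{prop}\label{prop group}
Let $F:\CO\to\BR$ be Lipschitz and supported in a fixed bounded set, and put $\mathcal S_L(F)=L^{-d}\sum_{\phi\in\Gamma}F(\phi/L)$. For $L'\ge L>0$ we have
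$$\vert\mathcal S_L(F)-\mathcal S_{L'}(F)\vert\lesssim\Vert F\Vert_{\Lip}L^{-c}.$$
\end{prop}
\begin{proof}
We may assume that $\Vert F\Vert_{\Lip}\le1$ and that $F$ is supported in $\{\Vert A\Vert\le1\}$. By Lemma \ref{lem shadows} the sums $\mathcal S_L(F)$ are bounded, which settles the case $L\le1$.

We make two reductions. Choose a Lipschitz function $\xi$ supported in $[1/4,1]$ with $\sum_{j\in\mathbb Z}\xi(2^jt)=1$ for $t>0$, and set $F_j(A)=F(2^{-j}A)\,\xi(\Vert A\Vert)$. Then
$$\mathcal S_L(F)=\sum_{j\ge-1}2^{-jd}\mathcal S_{2^{-j}L}(F_j),\qquad\Vert F_j\Vert_{\Lip}\lesssim1.$$
Since $c<d$, it suffices to treat functions supported in $\{1/4\le\Vert A\Vert\le1\}$. By Lemma \ref{lem boxes}(a) and a partition of unity with four members, we may also assume that $\iota(A\lambda,\mu)\ge c_0$ on the support of $F$, for fixed $\lambda,\mu\in\Lambda$.

Let $\eta_\lambda,\eta_\mu\ge0$ be Lipschitz functions of integral one supported in $B_\lambda$ and $B_\mu$. Let $\eta:\CQ\to[0,1]$ be Lipschitz, compactly supported and equal to $1$ on $\Omega$. Define
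$$\Phi\big((x,v),(u,y)\big)=\eta_\lambda(u)\,\eta_\mu(v)\,\eta(x,v)\,\eta(u,y)\cdot F\Big(\frac{x\otimes y}{\iota(x,v)}\Big).$$
The area $\iota(x,v)$ is bounded below on the support of $\eta$, so $\Vert\Phi\Vert_{\Lip}\lesssim1$.

Let $L\ge1$ and $T=\log L$, and write $A=\phi/L$. If $x=Au$, then $\phi^{-1}g_T(x,v)=(u,A^*v)$. The substitution $x=Au$ scales the Thurston measure by $L^{-d}$. Therefore
$$I_T(\Phi)=\frac1{L^d}\sum_{\phi\in\Gamma}\iint\eta_\lambda(u)\eta_\mu(v)\,\eta(Au,v)\,\eta(u,A^*v)\,F(A_{u,v})\,du\,dv,$$
where $A_{u,v}=(Au\otimes A^*v)/\iota(Au,v)$. By Lemma \ref{lem boxes}(b), the same expression with $F(A)$ in place of $F(A_{u,v})$ equals $\mathcal S_L(F)$. By Lemma \ref{lem boxes}(c), only mapping classes with $\Vert\phi\Vert\lesssim L$ contribute to either expression.

For all but $O(L^{d-c})$ of them, $A$ is within $O(L^{-c})$ of a rank one operator. In that case
$$\iota(Az,w)\,\iota(Au,v)-\iota(Az,v)\,\iota(Au,w)=O(L^{-c})$$
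for $\vert z\vert=\vert w\vert=1$. This means that $\Vert A-A_{u,v}\Vert\lesssim L^{-c}$ wherever the cutoffs do not vanish. We conclude that $\mathcal S_L(F)=I_{\log L}(\Phi)+O(L^{-c})$, and Lemma \ref{lem mixing} completes the proof.
\end{proof}

\section{From laminations to curves}\label{sec curves}
This section is purely geometric. We first compare our two metrics on $\ML$.

\begin{lem}\label{lem holder}
On bounded subsets of $\ML$ we have $\dist(x,x')\lesssim\rho(x,x')^{1/3}$.
\end{lem}
\begin{proof}
The cones of finitely many birecurrent train tracks cover $\ML$, and they are polyhedral in Dehn--Thurston coordinates \cite{PH}. Cutting a shortest path into boundedly many pieces, we may assume that $x$ and $x'$ are carried by one of these tracks.

For an oriented train path $P$ with $n$ branches, let $x(P)$ be the transverse measure of the leaves following $P$ in the band complex of $x$. These leaves form an intersection of $n$ intervals whose endpoints are linear in the weights, with coefficients $O(n)$. So $\vert x(P)-x'(P)\vert\lesssim n\rho(x,x')$. Parallel leaves with different itineraries are separated by a leaf which hits a cusp within $n$ steps. Hence, as in \cite{BS}, only $O(n)$ paths have $x(P)>0$.

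For $D\in\mathcal D$, let $D(P)=O(n)$ be the value of $D$ on the endpoints of a lift of $P$. We claim that
$$\ell_D(x)=\frac1{2n}\sum_Px(P)D(P)+O(\vert x\vert/n).$$
Train paths lift to uniform quasi-geodesics, along which $D$ is additive up to $O(1)$. For a closed curve carried by the track, the claim follows by cutting a lift into blocks of $n$ branches and averaging over the starting point. It extends to the whole cone by additivity, homogeneity and continuity.

Thus $\vert\ell_D(x)-\ell_D(x')\vert\lesssim n^2\rho(x,x')+1/n$. Now take $n\asymp\rho(x,x')^{-1/3}$.
\end{proof}

\begin{lem}\label{lem smoothing}
For every curve $\gamma$ and every $\phi\in\Gamma$ there is $\alpha\in\ML$ with $\dist(\phi\gamma,\alpha)\lesssim1$.
\end{lem}
\begin{proof}
The geodesic $\phi\gamma$ has $K$ crossings, counted with multiplicity, where $K$ depends only on $\gamma$. We resolve them one at a time, ordering the strands at a multiple point by a small perturbation.

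To a system of loops associate the product of the absolute values of the traces of their holonomies. By the identity $\tr X\tr Y=\tr XY+\tr XY^{-1}$, the product for a system is at most the sum of the products for its two resolutions at any crossing. We always choose the resolution with the larger product.

We end up with at most $K+1$ piecewise geodesic loops $s_j$, made of $O(1)$ subarcs of $\phi\gamma$, which can be perturbed to be simple and disjoint. Their total length is $\ell(\phi\gamma)$. Let $l_j$ be the translation length of $s_j$. An element of translation length $l$ has $e^{l/2}\le\vert\tr\vert\le2e^{l/2}$, so $\sum l_j\ge\ell(\phi\gamma)-O(1)$. Hence each $s_j$ has length $l_j+O(1)$. In particular the trivial and peripheral loops have bounded length. The other loops define a point $\alpha\in\ML$.

Lift one of these other loops to a path with corners $p_0,\dots,p_n=\zeta p_0$, where $\zeta$ is the corresponding deck transformation. Then
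$$l_j\le\vert p_0p_n\vert\le\sum_i\vert p_ip_{i+1}\vert\le l_j+O(1).$$
It follows that each $p_i$ is within $O(1)$ of $[p_0,p_{i+1}]$. As $l_j$ is bounded below, it also follows that $p_0$ is within $O(1)$ of the axis of $\zeta$. For $D\in\mathcal D$ we get
$$\ell_D(s_j)=D(p_0,p_n)+O(1)=\sum_iD(p_i,p_{i+1})+O(1).$$
So $\ell_D(\alpha)$ is, up to $O(1)$, the sum of the values of $D$ on all our subarcs. The same holds for $\ell_D(\phi\gamma)$.
\end{proof}

A rank one operator $R=a\otimes b$ acts on multicurves by $R\gamma=\iota(\gamma,b)a$. This lamination is characterized by $\iota(R\gamma,w)=\iota(\gamma,R^*w)$ for all $w\in\ML$.

\begin{lem}\label{lem curves}
Fix a multicurve $\gamma$. For rank one operators $R,R'$ of bounded norm, $L\ge1$ and $\Vert\phi\Vert\lesssim L$ we have
$$\dist(R\gamma,R'\gamma)\lesssim\Vert R-R'\Vert^{1/9},\qquad\dist(\phi\gamma/L,R\gamma)\lesssim\big(\Vert\phi/L-R\Vert+1/L\big)^{1/9}.$$
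\end{lem}
\begin{proof}
By linearity we may assume that $\gamma$ is a curve. For operators $A,A'$ of bounded norm and $\vert w\vert=1$, Lemma \ref{lem holder} and \eqref{eq iota lip} give
$$\vert\iota(\gamma,A^*w)-\iota(\gamma,A'^*w)\vert\lesssim\Vert A-A'\Vert^{1/3}.$$
So $\rho(R\gamma,R'\gamma)\lesssim\Vert R-R'\Vert^{1/3}$, and Lemma \ref{lem holder} gives the first bound.

Let $\alpha$ be as in Lemma \ref{lem smoothing}. Then
$$\iota(\alpha/L,w)=\iota(\gamma,\phi^{-1}w/L)+O(1/L)=\iota(R\gamma,w)+O\big(\Vert\phi/L-R\Vert^{1/3}+1/L\big).$$
This bounds $\rho(\alpha/L,R\gamma)$, and the second bound follows from Lemma \ref{lem holder} and $\dist(\phi\gamma/L,\alpha/L)\lesssim1/L$.
\end{proof}

Finally, every point of an orbit is reached by a mapping class of the expected size.

\begin{lem}\label{lem representative}
Let $\vec\gamma^o$ be a $k$-multicurve and $\gamma$ the sum of its components. Every coset $\phi\Stab(\vec\gamma^o)$ contains an element of norm $O(\ell(\phi\gamma))$.
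\end{lem}
\begin{proof}
Let $G_0$ be the union of $\partial\Sigma$ and the geodesics in $\phi\gamma$. Add to it the edges of a fixed triangulation of $\Sigma$ by convex triangles. We get a graph of length $O(\ell(\phi\gamma))$ whose faces are disks. As long as possible, delete an edge outside $G_0$ which either separates two distinct faces or has an endpoint of valence one.

The faces of the final graph $G$ are still disks, and there is exactly one in each component of $\Sigma\setminus G_0$. So the Euler characteristic of $G$ is bounded. Since $G$ has no vertices of valence one, it has boundedly many edges after erasing those of valence two. Consequently the data consisting of $\Sigma$, $G$ and the labeled edge paths of the curves in $\phi\gamma$ fall into finitely many classes up to orientation preserving homeomorphism.

For each class that occurs, fix a mapping class $\phi_j$ realizing it, with graph $G_j$. If $\phi$ is in the $j$-th class, there is a homeomorphism $\theta$ with $\theta(G_j)=G$ and $\theta\phi_j\vec\gamma^o=\phi\vec\gamma^o$. Each curve $\alpha_i$ from fact (3) is homotopic to a fixed edge path in $G_j$, so $\ell(\theta\alpha_i)\lesssim\ell(\phi\gamma)$. By \eqref{eq matrix}, $\Vert\theta\phi_j\Vert\lesssim\Vert\theta\Vert\lesssim\ell(\phi\gamma)$.
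\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec main}
Let $H=\Stab(\vec\gamma^o)$ and let $\gamma$ be the sum of the components of $\vec\gamma^o$. We may assume that $\Vert f\Vert_{\Lip}\le1$. Fix $\epsilon\in(0,1/2]$.

\subsection*{Unfolding the orbit}
By Lemma \ref{lem representative} there is $C_0\ge1$ such that every coset $\phi H$ with $f(\phi\vec\gamma^o/L)\neq0$ contains an element of norm at most $C_0L$. For $A\in\CO$ set
$$w(A)=\chi(\Vert A\Vert/C_0),\qquad Z(A)=\sum_{h\in H}w(Ah).$$
The quantity $Z(\phi/L)$ is finite and depends only on $\phi H$. It is at least $1$ on the cosets just mentioned. Hence
\begin{equation}\label{eq unfold}
\int f\,dm(\vec\gamma^o,L)=\frac1{L^d}\sum_{\phi\in\Gamma}f(\phi\vec\gamma^o/L)\frac{w(\phi/L)}{\max(1,Z(\phi/L))}.
\end{equation}

\subsection*{Regularizing the weight}
Define $W:\CO\to[0,1]$ by
$$W(A)=\big(1-\chi(\sigma_\gamma(A)/\epsilon)\big)\cdot\frac{w(A)}{\max(1,Z(A))},$$
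with $W=0$ where $\sigma_\gamma\le\epsilon$. Since $H$ fixes $\gamma$, for $h\in H$ and $z\in\ML$ we have
$$\sigma_\gamma(A)\vert hz\vert\le\vert Ahz\vert+\iota(\gamma,hz)\lesssim(\Vert Ah\Vert+1)\vert z\vert.$$
So where $\sigma_\gamma(A)\ge\epsilon$, only elements with $\Vert h\Vert\lesssim1/\epsilon$ contribute to $Z(A)$. We can thus restrict the sum $Z$ to these elements without changing $W$. There are $O(\epsilon^{-d})$ of them by Lemma \ref{lem shadows}, and each function $A\mapsto w(Ah)$ is $O(1/\epsilon)$-Lipschitz. It follows that
$$\Vert W\Vert_{\Lip}\lesssim\epsilon^{-d-1}.$$
Using $W(\phi/L)$ as the weight in \eqref{eq unfold} affects only the terms with $\Vert\phi\Vert\le2C_0L$ and $\sigma_\gamma(\phi/L)\le2\epsilon$. By Lemma \ref{lem thin}, this changes the right side by $O(\epsilon^c)$.

\subsection*{Regularizing the test function}
Let $\mathcal R$ be the set of rank one operators of norm at most $C_1$, where $C_1$ is a large constant. By Lemma \ref{lem curves}, the function $R\mapsto f(R\vec\gamma^o)$ is H\"older on $\mathcal R$ with exponent $1/9$. Let $f_\epsilon:\CO\to[-1,1]$ be the truncation of
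$$A\mapsto\inf_{R\in\mathcal R}\big(f(R\vec\gamma^o)+\Vert A-R\Vert/\epsilon\big).$$
It is $1/\epsilon$-Lipschitz, and $f_\epsilon(R)=f(R\vec\gamma^o)+O(\epsilon^{1/8})$ for $R\in\mathcal R$. Proposition \ref{prop rank one} and Lemma \ref{lem curves} now show that
$$f(\phi\vec\gamma^o/L)=f_\epsilon(\phi/L)+O(\epsilon^c+L^{-c}/\epsilon)$$
for all but $O(L^{d-c})$ of the $\phi$ with $\Vert\phi\Vert\le2C_0L$.

\subsection*{Conclusion}
We have shown that for all $L\ge1$
$$\int f\,dm(\vec\gamma^o,L)=\mathcal S_L(f_\epsilon W)+O(\epsilon^c+L^{-c}/\epsilon).$$
The function $f_\epsilon W$ does not depend on $L$. It is supported in $\{\Vert A\Vert\le2C_0\}$ and has Lipschitz norm $O(\epsilon^{-d-1})$. By Proposition \ref{prop group}, for $L'\ge L$ we get
$$\left\vert\int f\,dm(\vec\gamma^o,L)-\int f\,dm(\vec\gamma^o,L')\right\vert\lesssim\epsilon^c+\epsilon^{-d-1}L^{-c}.$$
Take $\epsilon=\frac12L^{-c/(d+2)}$ and let $L'\to\infty$. The second integral tends to $\int f\,d\FN_{\vec\gamma^o}$ by \cite{ES}. The resulting exponent depends only on $\Sigma$, and Theorem \ref{main} is proved.\qed

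\section{Counting, lengths and ratios}\label{sec counting}
In this section $\kappa$ is the exponent of Theorem \ref{main} and $\FN=\FN_{\vec\gamma^o}$. The orbit of $\vec\gamma^o$ and the support of $\FN$ lie in a closed cone on which any given length function is comparable to $\sum_i\ell(\nu_i)$. After taking the maximum with a small multiple of this sum, we may assume that our length functions are comparable to it everywhere.

\begin{proof}[Proof of Theorem \ref{thm counting}]
By \eqref{eq limit} we have $\FN(\{F\le t\})=Ct^d$ with $C=\FN(\{F\le1\})>0$. The indicator function of $\{F\le1\}$ lies between two functions of $F$ which are $O(1/\epsilon)$-Lipschitz and differ only where $\vert F-1\vert\le\epsilon$. Applying Theorem \ref{main} to both gives
$$m(\vec\gamma^o,L)(\{F\le1\})=C+O(\epsilon+L^{-\kappa}/\epsilon).$$
With $\epsilon\asymp L^{-\kappa/2}$ we obtain the theorem with exponent $\kappa/2$.
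\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lengths}]
Let $\tilde u(\vec\nu)$ be the expression to be averaged, evaluated on a tuple of non-zero currents, and write $F(\vec\nu)=\sum_iF(\nu_i)$. The function
$$f(\vec\nu)=\tilde u(\vec\nu)\cdot\chi\Big(1+\frac{F(\vec\nu)-1}\epsilon\Big)\cdot\prod_i\Big(1-\chi\Big(\frac{F(\nu_i)}\epsilon\Big)\Big)$$
has Lipschitz norm $O(1/\epsilon)$. It agrees with $\tilde u\cdot1_{\{F\le1\}}$ outside the set $\{1<F\le1+\epsilon\}$ and the open sets $X_i=\{F(\vec\nu)<3,\ F(\nu_i)<3\epsilon\}$. By the previous proof, the first set has mass $O(\epsilon+L^{-\kappa/2})$ for both $m(\vec\gamma^o,L)$ and $\FN$.

By Lemma \ref{lem representative}, an atom of $m(\vec\gamma^o,L)$ in $X_i$ has the form $\phi\vec\gamma^o/L$ with $\Vert\phi\Vert\lesssim L$. Let $\alpha$ be the simple curve that fact (4) associates to $\gamma_i^o$. Then $\vert\phi\alpha\vert\lesssim\ell(\phi\gamma^o_i)\lesssim\epsilon L$, so $\sigma_\alpha(\phi/L)\lesssim\epsilon$. Lemma \ref{lem thin} gives $m(\vec\gamma^o,L)(X_i)\lesssim\epsilon^c$. Since $X_i$ is open, also $\FN(X_i)\lesssim\epsilon^c$.

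Apply Theorem \ref{main} to $f$ with $\epsilon\asymp L^{-\kappa/2}$. We get
$$\int_{\{F\le1\}}\tilde u\,dm(\vec\gamma^o,L)=\int_{\{F\le1\}}\tilde u\,d\FN+O(L^{-c}).$$
Divide by the same estimate for $u=1$. Since $\tilde u(\mathbb D(a,\lambda))=u(a,(t,\dots,t))$ with $t=G(\lambda)/F(\lambda)$, the main term is the one claimed.
\end{proof}

\section{An example}\label{sec example}
We now prove Theorem \ref{thm sharp}, with $\vec\gamma^o=(\alpha_1,\dots,\alpha_N)$ the tuple from fact (3). These curves fill, so the tuple has finite stabilizer. The reason for the slow convergence is that a typical mapping class is not too close to having rank one.

\begin{lem}\label{lem far}
Fix $\epsilon>0$. For all large $L$ there are $\gtrsim L^d$ mapping classes $\phi$ with $\Vert\phi\Vert\asymp L$ such that $\phi/L$ is at distance $\gtrsim L^{\vartheta-1-\epsilon}$ from every rank one operator.
\end{lem}
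\begin{proof}
The differential $q_0$ lies in the principal stratum and has no vertical or horizontal saddle connections. So it has a neighborhood $O_1\times O_2$ on which the real and imaginary periods are train track coordinates for the two laminations. In these coordinates $\iota$ is a non-degenerate bilinear form on $O_1\times O_2$. Let $O\subset O_1\times O_2$ be a smaller, relatively compact neighborhood of $q_0$, and put $T=\log L$.

By \eqref{eq mixing}, the set of $q\in O$ with $g_Tq\in\Gamma O$ has measure $\gtrsim1$ for large $L$. By Oseledets' theorem, we can remove from it a set of measure $o(1)$ so that the second singular value of the cocycle at time $T$ is at least $L^{\vartheta-\epsilon}$ on the rest. For a given $\phi$, the points $q\in O$ with $\phi^{-1}g_Tq\in O$ lie in $\frac1L\phi(O_1)\times O_2$, which has measure $O(L^{-d})$. Thus $\gtrsim L^d$ mapping classes arise from the remaining points.

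Consider one of them, with its point $q=(x,y)$. Write $A=\phi/L$ and $\phi^{-1}g_Tq=(x',y')$, so that $x=Ax'$ and $y'=A^*y$. We have $\Vert A\Vert\gtrsim1$ because $x=Ax'$, and $\Vert A\Vert\lesssim1$ by Lemma \ref{lem boxes}(c). Hence $A$ maps a ball $B\subset O_1$ of definite radius about $x'$ into $O_1$, and $A^*$ maps a ball about $y$ into $O_2$.

For $w$ in the latter ball, $\iota(Az,w)=\iota(z,A^*w)$ is linear in $z\in B$. So $\phi$ agrees on $B$ with a linear map $J$. Near $x'$ the map $\phi$ is the change of period coordinates along the orbit segment, so $\pm J^{-1}$ is the matrix of the cocycle. As the cocycle is symplectic, the second singular value of $J$ is $\gtrsim L^{\vartheta-\epsilon}$.

On the other hand, suppose that $A$ is within $\eta$ of a rank one operator. Then $A(B)$ lies within $O(\eta)$ of the ray through $x$. By fact (3), the second singular value of $J/L$ is $O(\eta)$. Therefore $\eta\gtrsim L^{\vartheta-1-\epsilon}$.
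\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sharp}]
For $\vec\nu\in\CC(\Sigma)^N$ set $F_0(\vec\nu)=\sum\ell(\nu_i)$. Let $Y(\vec\nu)$ be the largest absolute value of a $2\times2$ minor of the matrix $(\iota(\nu_i,\alpha_j))_{i,j}$. By \eqref{eq limit}, $Y$ vanishes on the support of $\FN_{\vec\gamma^o}$.

Suppose that $\Vert A\Vert\asymp1$, and let $\iota(A\alpha_i,\alpha_j)$ be the largest entry of the matrix of $A\vec\gamma^o$. By \eqref{eq matrix}, $A$ is within $O(Y(A\vec\gamma^o))$ of the rank one operator $(A\alpha_i\otimes A^*\alpha_j)/\iota(A\alpha_i,\alpha_j)$. Lemma \ref{lem far} therefore provides $\gtrsim L^d$ points $\vec\gamma$ of the orbit with
$$F_0(\vec\gamma)\asymp L\qquad\text{and}\qquad Y(\vec\gamma/L)\gtrsim L^{\vartheta-1-\epsilon}.$$
For large $C$, the Lipschitz function $f=\chi(F_0/C)\cdot Y$ thus satisfies
$$\int f\,d\FN_{\vec\gamma^o}=0,\qquad\int f\,dm(\vec\gamma^o,L)\gtrsim L^{\vartheta-1-\epsilon}.$$
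As $\epsilon$ is arbitrary, Theorem \ref{main} cannot hold with $\kappa>1-\vartheta$.

Now consider the length functions $F_0$ and $F_1=F_0+Y/F_0$. They agree on the support of $\FN_{\vec\gamma^o}$, so their counting functions $n_0(t)\ge n_1(t)$ have the same main term. For large $C$,
$$\int_0^{CL}\big(n_0(t)-n_1(t)\big)\,dt\ge\sum_{\vec\gamma\in\Gamma\cdot\vec\gamma^o,\ F_1(\vec\gamma)\le CL}\big(F_1(\vec\gamma)-F_0(\vec\gamma)\big)\gtrsim L^{d+\vartheta-\epsilon}.$$
If both error terms were $O(t^{d-\kappa})$, the left side would be $O(1+L^{d+1-\kappa})$. This forces $\kappa\le1-\vartheta$.
\end{proof}

\end{document}
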